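# Pseudo-Anosov maps with small translation length on the curve graph: normal generation, homology and Heegaard genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a pseudo-Anosov map of a closed surface of genus $g$, with asymptotic translation length $\ell_{\mathcal C}(f)$ on the curve graph. We show that the surface has a triangulation in which $f$ maps all but $O(g^2\ell_{\mathcal C}(f))$ edges to edges. We deduce that pseudo-Anosov elements of proper normal subgroups satisfy $\ell_{\mathcal C}(f)\ge 1/(756g)$, answering a question of Margalit. We prove the Baik–Kim–Wu conjecture that the least translation length among pseudo-Anosov maps fixing a $k$-dimensional subspace of homology is comparable to $(k+1)/g^2$. We also show that $f$ normally generates the mapping class group whenever its mapping torus has volume less than $cg$, for a universal $c>0$. This proves a conjecture of Baik, Kin, Shin and Wu.

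## 1. Introduction

Let $S=S_g$ be a closed oriented surface of genus $g\ge2$. For $f\in\operatorname{Mod}(S)$, let
$$\ell_{\mathcal C}(f)=\lim_{j\to\infty} d_{\mathcal C}(c,f^jc)/j$$
be its asymptotic translation length on the curve graph. Let $M_f$ be the mapping torus, and let $m(f)=b_1(M_f)-1$ be the dimension of the subspace of $H_1(S;\mathbb R)$ fixed by $f$. Put
$$L_{\mathcal C}(k,g)=\inf\{\ell_{\mathcal C}(f): f\text{ pseudo-Anosov},\ m(f)\ge k\}.$$
We write $\asymp$ for equality up to universal multiplicative constants.

### Previous results

**Homology.** Gadre and Tsai [GT] proved $L_{\mathcal C}(0,g)\asymp 1/g^2$. For the Torelli group, Baik and Shin [BS] proved $L_{\mathcal C}(2g,g)\asymp 1/g$. Baik, Kim and Wu [BKW] proved
$$\frac{C}{g(2g-k+1)}\le L_{\mathcal C}(k,g)\le C'\,\frac{k+1}{g\log g}.$$
They conjectured that the true order is $k/g^2$, which must be read as $(k+1)/g^2$ to include $k=0$. They obtained the conjectured upper bound along one sequence of pairs $(k,g)$. The corresponding problem for Teichmüller space was solved by Agol, Leininger and Margalit [ALM].

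**Normal generation.** Lanier and Margalit [LM] proved that a pseudo-Anosov map with stretch factor less than $\sqrt2$ normally generates $\operatorname{Mod}(S)$. Margalit asked whether there is a universal $C>0$ such that all pseudo-Anosov elements of proper normal subgroups satisfy $\ell_{\mathcal C}\ge C/g$ [BKSW, Question 1.2]. The bound was known for the Torelli group [BS], and [BKW] gave non-Torelli examples limiting the size of $C$. The survey [BK] describes the question as wide open.

**Fibered cones.** Following another question of Margalit, Baik, Kin, Shin and Wu conjectured that all but finitely many primitive classes in a fibered cone of a closed hyperbolic 3-manifold have normally generating monodromy [BKSW, Conjecture 1.3]. They proved this on two-dimensional rational slices of the cone.

### New results

We settle all three problems. Our first result describes the structure of maps with small translation length.

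**Theorem 1.** *Let $F$ be a pseudo-Anosov homeomorphism of $S_g$, with mapping class $f$. There is a triangulation of $S_g$ by saddle connections in which $F$ maps all but at most $1512(g-1)^2\ell_{\mathcal C}(f)$ edges to edges. Moreover,*
$$b_1(M_f)\le\operatorname{rank}\pi_1(M_f)\le \operatorname{Heegaard\ genus}(M_f)\le 1+1512(g-1)^2\ell_{\mathcal C}(f).$$

No bound on the stretch factor is assumed.

**Theorem 2.** *For every $g\ge2$, every pseudo-Anosov element $f$ of a proper normal subgroup of $\operatorname{Mod}(S_g)$ satisfies*
$$\ell_{\mathcal C}(f)\ge\frac1{756\,g}.$$

The order $1/g$ is optimal by [BS]. In particular, the least translation length of a pseudo-Anosov element is $\asymp1/g$ in every proper normal subgroup containing the Torelli group. This includes the level congruence subgroups, uniformly in the level.

**Theorem 3.** *There is a universal constant $C$ such that, for all $g\ge2$ and $0\le k\le 2g$,*
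$$\frac{\max(k,1)}{1512(g-1)^2}\le L_{\mathcal C}(k,g)\le C\,\frac{k+1}{g^2}.$$

**Theorem 4.** *There is a universal $c>0$ such that every pseudo-Anosov $f\in\operatorname{Mod}(S_g)$ with $\operatorname{vol}(M_f)<cg$ normally generates $\operatorname{Mod}(S_g)$. Consequently, all but finitely many primitive fibered classes of a closed orientable hyperbolic 3-manifold have normally generating monodromy.*

Kojima and McShane [KM] proved $\operatorname{vol}(M_f)\le3\pi|\chi(S)|\log\lambda(f)$, where $\lambda(f)$ is the stretch factor. So Theorem 4 contains the Lanier–Margalit theorem, apart from the value of the constant. The linear bound is optimal, because the Torelli groups contain pseudo-Anosov maps with stretch factors bounded independently of $g$ [FLM].

Section 2 introduces an integer $\delta(f)\le 2g$ that controls both Heegaard genus and normal generation. Section 3 bounds $\delta(f)$ in terms of $\ell_{\mathcal C}(f)$, using an Euler circuit in the dual graph of the veering triangulation. Section 4 constructs the examples for Theorem 3. Section 5 proves Theorem 4.

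## 2. Strings of edges

Graphs and homeomorphisms in this section are piecewise linear. A finite graph $\Gamma\subset S$ is *cellular* if its complementary components, called *faces*, are open discs. Loops and multiple edges are allowed.

**Definition.** A *string decomposition* for $f\in \operatorname{Mod}(S)$ consists of:

- a representative homeomorphism $F$;
- a cellular graph $\Gamma$ whose vertex set is $F$-invariant;
- a partition of the edges of $\Gamma$ into *strings*, which are sequences of distinct edges $e,Fe,\dots,F^re$ with $r\ge0$.

Let $\delta(f)$ be the least number of strings in such a decomposition.

A graph with one vertex and $2g$ edges, each a string by itself, shows that $1\le\delta(f)\le2g$.

**Proposition 2.1.** *The Heegaard genus of $M_f$ is at most $\delta(f)+1$.*

*Proof.* Take a decomposition with $\delta=\delta(f)$ strings and vertex set $V$. Let $\Gamma^-$ be obtained from $\Gamma$ by deleting the interior of the last edge of each string. In $M_f=S\times[0,1]/((x,1)\sim(Fx,0))$, consider the connected 2-complex
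$$K=(\Gamma\times0)\cup(\Gamma^-\times[0,1]).$$

For a string $e_0,\dots,e_r$ with $r\ge1$, the edge $e_r$ is a free face of the square $e_{r-1}\times[0,1]$. Collapse this square, then the preceding one, and so on. In this way $K$ collapses to a connected graph with $|V|$ vertices and $|V|+\delta$ edges. Hence a regular neighbourhood of $K$ is a handlebody of genus $\delta+1$.

The exterior of $K$ has connected boundary, so it is connected. Cut it along the discs given by the faces of $\Gamma$ in $S\times0$. The result is homeomorphic to $Y\times[0,1]$, where $Y$ is the exterior of $\Gamma^-$ in $S$. Every component of $Y$ has boundary, so $Y\times[0,1]$ is a union of handlebodies. Therefore the exterior of $K$ is a handlebody. ∎

We use the following form of the well-suited curve criterion of Lanier and Margalit [LM]. Write $T_c$ for the Dehn twist about $c$.

**Lemma 2.2.** *Let $g\ge3$. If there are simple closed curves $a,c$ with $i(a,c)=1$ and $i(a,f(c))=0$, then $f$ normally generates $\operatorname{Mod}(S)$.*

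*Proof.* Let $Q$ be the quotient by the normal closure of $f$. In $Q$ we have $T_c=T_{f(c)}$, so $T_a$ and $T_c$ commute. They also satisfy the braid relation, so they are equal. By conjugation, twists about any two curves meeting once are equal in $Q$. Thus all the Lickorish generators have the same image, and $Q$ is cyclic. Since $\operatorname{Mod}(S)$ is perfect for $g\ge3$ (see [FM]), $Q$ is trivial. ∎

**Proposition 2.3.** *If $g\ge3$ and $\delta(f)<2g$, then $f$ normally generates $\operatorname{Mod}(S)$.*

*Proof.* Among decompositions with $\delta(f)$ strings, choose one with the fewest edges. We claim that $\Gamma$ has only one face.

Otherwise the boundary of a face is a nonzero mod 2 cycle $z$ in $\Gamma$ that is null-homologous in $S$. If $z$ contains no last edge of a string, then $Fz$ is another such cycle. Iterating, we reach such a cycle containing a last edge $e$. This cycle bounds a union of faces, so the faces on the two sides of $e$ are distinct. Deleting $e$ leaves a cellular graph and does not increase the number of strings. This contradicts minimality.

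Since there is one face, $b_1(\Gamma)=2g$. After deleting the $\delta(f)<2g$ last edges, an embedded cycle $c$ remains. Then $Fc\subset\Gamma$. Choose a string that meets $c$, and let $e$ be its first edge lying in $c$. Then $e$ is not an edge of $Fc$.

The unique face lies on both sides of $e$. Hence some simple closed curve $a$ crosses $e$ once and otherwise misses $\Gamma$. It meets $c$ once and misses $Fc$, so Lemma 2.2 applies. ∎

## 3. Translation length bounds the number of strings

Let $F$ be a pseudo-Anosov homeomorphism of $S$. Give $S$ the associated singular flat metric, in which $F$ is affine. Let $X$ be the complement of the singularities, and put $N=2|\chi(X)|$. There are at most $4g-4$ singularities, so
$$N\le12(g-1).$$
Every ideal triangulation of $X$ has $N$ triangles and $3N/2$ edges.

### 3.1. From curves to arcs

Let $\mathcal A$ be the arc and curve graph of $X$, and let $\ell_{\mathcal A}(f)$ be the asymptotic translation length of $F|_X$ on it.

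**Lemma 3.1.** $\ell_{\mathcal A}(f)\le\ell_{\mathcal C}(f)$.

*Proof.* The flat metric on $S$ is locally CAT(0). Every essential curve has a geodesic representative that is a concatenation of saddle connections, and $F$ maps geodesics to geodesics.

Suppose two closed geodesics cross transversely at a nonsingular point. Then they have lifts to the universal cover that cross. By convexity these lifts meet only once and diverge in both directions, so their endpoints are linked. It follows that geodesic representatives of disjoint curves have no such crossing.

Let $c_0,\dots,c_k=f^jc_0$ be a geodesic in the curve graph of $S$, with $j\ge1$. Choose a saddle connection $e_i$ in a geodesic representative of each $c_i$, with $e_0$ independent of $j$ and $e_k=F^je_0$. Each $e_i$ has constant slope, so it is an embedded essential arc in $X$. Consecutive ones are equal or disjoint in $X$. Thus $d_{\mathcal A}(e_0,F^je_0)\le d_{\mathcal C}(c_0,f^jc_0)$. ∎

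### 3.2. The veering triangulation

We use the veering triangulation of Agol [A], in the form given by Guéritaud [G]; see also [MT, §§2–3]. It is an ideal triangulation $\tau$ of $X\times\mathbb R$. Its edges project homeomorphically to distinct saddle connections, called *$\tau$-edges*. Its triangles are transverse to the vertical lines.

A *section* is a subcomplex of $\tau$ that is the graph of a continuous function $X\to\mathbb R$. It projects to an ideal triangulation of $X$. Sections are partially ordered by pointwise comparison. We need four known facts.

- **(V1)** Every tetrahedron has two bottom faces and two top faces.
- **(V2)** There is an automorphism $\Phi$ of $\tau$, covering $F$ or $F^{-1}$ and preserving the upward direction, such that $\langle\Phi\rangle$ acts freely on simplices with finitely many orbits. There is a section $\Sigma_0\le\Phi\Sigma_0$ such that each tetrahedron lies between $\Phi^i\Sigma_0$ and $\Phi^{i+1}\Sigma_0$ for exactly one $i$. This is the layered structure of the triangulation.
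- **(V3)** Any family of pairwise disjoint $\tau$-edges lies in the projection of a section [MT, §3, Extension Lemma].
- **(V4)** Any two $\tau$-edges are joined by a geodesic of $\mathcal A$ consisting of $\tau$-edges [MT, Theorem 1.4].

Strenner [St] previously used the veering triangulation to study translation lengths in the arc complex.

The pointwise minimum and maximum of two sections are sections. Indeed, the two sections intersect in a subcomplex, and over each component of the complement of its projection, one is strictly above the other. It follows that the pointwise $k$-th smallest of finitely many sections is a section.

Call a section $\Sigma$ *monotone* if $\Sigma\le\Phi\Sigma$.

For a tetrahedron $t$, let $h(t)$ be the integer $i$ in (V2). Thus $t$ lies above $\Phi^i\Sigma_0$ exactly when $h(t)\ge i$, and $h(\Phi t)=h(t)+1$. For a triangle $\sigma$, let $\sigma^-$ and $\sigma^+$ be the tetrahedra immediately below and above it. Then
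$$h(\sigma^+)-h(\sigma^-)=\#\{i:\sigma\subset\Phi^i\Sigma_0\}.\tag{1}$$

Define the *height* of $\sigma$ to be $h(\sigma)=h(\sigma^+)$. The *spread* of a section is the greatest difference between the heights of two of its triangles.

Suppose tetrahedra $t,t'$ share an edge $e$ and $h(t)<i\le h(t')$. Then $\Phi^i\Sigma_0$ separates them, so $\Phi^{-i}e$ is an edge of $\Sigma_0$. This can happen for at most $3N/2$ values of $i$. Therefore
$$|h(\sigma)-h(\sigma')|\le 3N/2\quad\text{whenever the triangles $\sigma,\sigma'$ share an edge.}\tag{2}$$

### 3.3. An Euler circuit

**Lemma 3.2.**

(a) *Every section satisfies $\Sigma\le\Phi^N\Sigma$.*

(b) *Every monotone section has spread less than $N$.*

*Proof.* Let $\Delta$ be the dual graph of $\tau$, with the edge dual to $\sigma$ directed from $\sigma^-$ to $\sigma^+$. A directed path can cross a section only upwards.

The finite connected graph $\Delta/\langle\Phi\rangle$ has two incoming and two outgoing edges at each vertex. It therefore has a directed Euler circuit. By (1), a lift of one traversal of this circuit increases $h$ by the number of triangles of $\Sigma_0$, which is $N$.

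The circuit visits every vertex, so every tetrahedron $t$ is joined to $\Phi^Nt$ by a directed path. If $t$ is above $\Phi^N\Sigma$, then $\Phi^{-N}t$ is above $\Sigma$, and hence so is $t$. This proves (a).

For (b), let $P$ be a bi-infinite lift of the circuit. Then $\Phi^NP=P$, and every triangle is crossed by one of the paths $P_i=\Phi^iP$, $i\in\mathbb Z/N$. Along each $P_i$ the function $h$ is nondecreasing and runs from $-\infty$ to $+\infty$. Every section lies between two translates of $\Sigma_0$, so $P_i$ crosses it exactly once.

Let $\Sigma$ be monotone, and let $\sigma_i$ be the triangle at which $P_i$ crosses it. Every triangle of $\Sigma$ is one of the $\sigma_i$. The path $P_{i+1}$ crosses $\Sigma$ at $\sigma_{i+1}$ and crosses $\Phi\Sigma$ at $\Phi\sigma_i$. Since $\Sigma\le\Phi\Sigma$,
$$h(\sigma_{i+1})\le h(\Phi\sigma_i)=h(\sigma_i)+1.$$
The indices are cyclic of order $N$, so (b) follows. ∎

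### 3.4. Sorting the translates of a section

For a monotone section, count the $\Phi$-orbits represented among its triangles. Let $s\ge1$ be the minimum of this number over all monotone sections.

**Lemma 3.3.** *Every section $\Sigma$, monotone or not, satisfies*
$$\operatorname{spread}(\Sigma)+\frac{3N}2\le\frac{7N^2}{s}.$$

*Proof.* For $1\le k\le N$, let $\Sigma^{(k)}$ be the pointwise $k$-th smallest of
$$\Sigma,\ \Phi\Sigma,\ \dots,\ \Phi^{N-1}\Sigma.$$
Then $\Phi\Sigma^{(k)}$ is the $k$-th smallest of the same list with $\Sigma$ replaced by $\Phi^N\Sigma$. By Lemma 3.2(a), every $\Sigma^{(k)}$ is monotone.

Let $\sigma$ be a triangle of $\Sigma$. It belongs to some $\Sigma^{(k)}$. By Lemma 3.2(b), the heights of the triangles of $\Sigma^{(k)}$ lie in an interval $[y,y+N]$. Each of these triangles is $\Phi^i\sigma'$ for some triangle $\sigma'$ of $\Sigma$ and some $0\le i<N$. They represent at least $s$ orbits. Hence the interval
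$$I_\sigma=[y-N,y+N]$$
contains $h(\sigma)$, and at least $s$ triangles of $\Sigma$ have their heights in it.

Choose a minimal subfamily of the intervals $I_\sigma$ covering the heights of all triangles of $\Sigma$, and let $r$ be its size. No point lies in three of these intervals, since one of the three would then be contained in the union of the other two. As $\Sigma$ has $N$ triangles, we get $rs\le2N$.

Since $\Sigma$ is connected, (2) shows that consecutive elements of its set of heights differ by at most $3N/2$. Therefore
$$\operatorname{spread}(\Sigma)\le 2Nr+\tfrac32N(r-1).$$
Adding $3N/2$ gives $7Nr/2\le7N^2/s$. ∎

**Lemma 3.4.** $s\le7N^2\ell_{\mathcal A}(f)$.

*Proof.* Fix an edge $e_0$ of $\tau$ and an integer $j\ge1$. By (V4), there are edges $e_0,\dots,e_k=\Phi^je_0$ projecting to a geodesic of $\mathcal A$. By (V3), each pair $e_{i-1},e_i$ lies in a section $\Sigma_i$, for $1\le i\le k$.

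Start at a triangle $\sigma$ of $\Sigma_1$ containing $e_0$. Move to a triangle of $\Sigma_1$ containing $e_1$, then to a triangle of $\Sigma_2$ containing $e_1$, and so on. Finish by moving from a triangle of $\Sigma_k$ containing $e_k$ to $\Phi^j\sigma$.

There are $k$ moves within sections and $k$ moves between triangles sharing an edge. The total change in height is $j$. So (2) and Lemma 3.3 give $j\le7kN^2/s$. Divide by $j$ and let $j\to\infty$. ∎

### 3.5. Consequences

**Proof of Theorem 1.** Let $\Sigma$ be a monotone section whose triangles represent $s$ orbits. The sections $\Phi^i\Sigma$ increase with $i$. So for each simplex $x$ of $\Sigma$, the set $\{i:\Phi^ix\subset\Sigma\}$ is a finite interval of integers. In particular, exactly $s$ triangles $\sigma$ of $\Sigma$ satisfy $\Phi\sigma\not\subset\Sigma$.

An edge $e$ of $\Sigma$ with $\Phi e\not\subset\Sigma$ has such a triangle on each side. So there are at most $3s/2$ such edges.

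Project $\Sigma$ to $S$ and add the singularities as vertices. The edges of the resulting triangulation form at most $3s/2$ strings for $F$; if $\Phi$ covers $F^{-1}$, read each string backwards. Lemmas 3.1 and 3.4 give
$$\delta(f)\le\frac{3s}2\le\frac{21}2N^2\ell_{\mathcal C}(f)\le1512(g-1)^2\ell_{\mathcal C}(f).\tag{3}$$
This proves the first assertion. The second follows from Proposition 2.1. ∎

**Proof of Theorem 2.** If $g\ge3$, Proposition 2.3 gives $\delta(f)=2g$. By (3),
$$\ell_{\mathcal C}(f)\ge \frac{2g}{1512(g-1)^2}\ge\frac1{756g}.$$
If $g=2$, use (3) and $\delta(f)\ge1$. ∎

**Proof of the lower bound in Theorem 3.** Proposition 2.1 gives $\delta(f)\ge\max(m(f),1)$. Apply (3). ∎

## 4. The upper bound in Theorem 3

As in [BKW, §3], we take quotients of an infinite cyclic cover of a fixed surface. To reach every genus we use two base surfaces. On one of them, the monodromy slides a handle along the cover. Homology in this section has real coefficients.

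### 4.1. Two infinite surfaces

Let $\beta\in\{0,1\}$. Form a surface $R$ of genus $2+\beta$ from the torus $\mathbb R^2/\mathbb Z^2$ by replacing a small disc with a one-holed torus $A$. If $\beta=1$, also replace a second disc with a one-holed torus $B$. Choose the two discs in disjoint horizontal annuli. When $\beta=0$, ignore all mention of $B$ below.

Let $\widehat R\to R$ be the infinite cyclic cover that unwraps the horizontal direction, and let $z$ generate its deck group. Thus $\widehat R$ is a cylinder with handles $A_i=z^iA_0$ and $B_i=z^iB_0$. We have
$$H_1(\widehat R)=\mathbb R\xi\ \oplus\ \bigoplus_{i\in\mathbb Z}H_1(A_i)\ \oplus\ \bigoplus_{i\in\mathbb Z}H_1(B_i),$$
where $\xi$ is the class of a circle around the cylinder.

Choose a Torelli element $\theta$ such that $c=\partial A$ and $\theta(c)$ fill $R$. A high power of a Torelli pseudo-Anosov map will do. By the Thurston–Penner construction [FM, Chapter 14], $\psi=T_cT_{\theta(c)}^{-1}$ is pseudo-Anosov. Both $A$ and $\theta(A)$ lift homeomorphically to $\widehat R$, since they carry the same homology. Hence all lifts of $c$ and $\theta(c)$ bound compact subsurfaces. Twisting about these lifts gives a lift of $\psi$ that acts trivially on $H_1(\widehat R)$.

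If $\beta=0$, let $P$ be the identity. If $\beta=1$, let $P$ slide $B$ once around its horizontal annulus. This map is a multitwist. It has a lift that fixes each $A_i$ pointwise, agrees with $z$ on each $B_i$, and fixes $\xi$.

Let $\lambda^\pm$ be the attracting and repelling laminations of $\psi$. We have $P\lambda^+\ne\lambda^-$. Otherwise $P\psi P^{-1}$ and $\psi$ would share one invariant lamination, hence both, so $P$ would interchange $\lambda^+$ and $\lambda^-$. But the stabilizer of this pair contains $\langle\psi\rangle$ with finite index, so it contains no nontrivial multitwist. By the usual north–south dynamics argument, $f_0=\psi^nP$ is therefore pseudo-Anosov for large $n$. Fix such an $n$.

Composing the lifts above gives a lift $w$ of $f_0$ that commutes with $z$. On homology, $w$ fixes $\xi$, is the identity on each $H_1(A_i)$, and agrees with $z$ on each $H_1(B_i)$. The homeomorphisms $z$ and $w$ generate a copy of $\mathbb Z^2$.

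Choose a proper continuous function $\eta:\widehat R\to\mathbb R$ with $\eta\circ z=\eta+1$ and $\eta|_{A_i}=i$. The function $\eta\circ w-\eta$ is $z$-invariant, hence bounded. Fix an integer $D\ge1$, valid for both values of $\beta$, such that
$$|\eta\circ w-\eta|\le D.$$
The constant $D$ is universal.

### 4.2. Closed quotients

**Lemma 4.1.** *Let $j\ge4D$, $d\ge2$ and $0<b<2d$ be integers with $\gcd(b,d)=1$. Put $a=jd$. The closed surface of genus $1+a+\beta(a+b)$ has a pseudo-Anosov mapping class $f$ with*
$$m(f)\ge2j\qquad\text{and}\qquad \ell_{\mathcal C}(f)\le\frac{32D}{da}.$$

*Proof.* Put $u=z^aw^b$. Since $bD\le a/2$,
$$a/2\le\eta\circ u-\eta\le3a/2.\tag{4}$$
So $\langle u\rangle$ acts freely, properly discontinuously and cocompactly. Let $S=\widehat R/\langle u\rangle$.

The element $u=(z^j)^dw^b$ is primitive in $\Lambda=\langle z^j,w\rangle$. The assignment $z^j\mapsto-b$, $w\mapsto d$ identifies $\Lambda/\langle u\rangle$ with $\mathbb Z$. Let $F$ be the homeomorphism of $S$ induced by the generator $1$, and let $f$ be its class. Then $w$ induces $F^d$.

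*The class $f$ is pseudo-Anosov.* The group of all lifts of elements of $\Lambda$ to the universal cover of $\widehat R$ is $\pi_1(M_f)$. It is a subgroup of the group of all lifts of elements of $\langle z,w\rangle$, which is $\pi_1(M_{f_0})$. Since $f_0$ is pseudo-Anosov, the latter group contains no $\mathbb Z^2$. So $f$ is neither periodic nor reducible.

*Homology.* The exact sequence of the infinite cyclic cover $\widehat R\to S$ gives
$$0\to H_1(\widehat R)/(u_*-1)H_1(\widehat R)\to H_1(S)\to\mathbb R\to0.$$
The map $u_*$ fixes $\xi$, shifts the $A$-summands by $a$, and shifts the $B$-summands by $a+b$. Thus
$$\dim H_1(S)=2+2a+2\beta(a+b),$$
which gives the stated genus.

The $A$-summands give a subspace $H_1(A)\otimes\mathbb R[\mathbb Z/a]$ of $H_1(S)$. On it, $f$ shifts the index by a multiple of $j$. Sums over residue classes modulo $j$ are therefore fixed, and $m(f)\ge2j$.

*Translation length.* Since $a\ge8D$, the integer $r=\lfloor a/(8D)\rfloor$ is at least $a/(16D)$. Let $\gamma$ be a nonseparating curve in $A_0$. Both $\gamma$ and $w^r\gamma$ lie in $\{|\eta|\le a/8\}$. By (4), their translates by nonzero powers of $u$ lie in $\{|\eta|\ge3a/8\}$.

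Choose an integer $i$ with $a/8<i<3a/8$. The handles $A_0$ and $A_i$ embed in $S$, by (4). If $\bar\gamma$ is the image of $\gamma$, then both $\bar\gamma$ and $F^{dr}\bar\gamma$ miss the image of $A_i$. Hence $d_{\mathcal C}(\bar\gamma,f^{dr}\bar\gamma)\le2$, and
$$\ell_{\mathcal C}(f)\le \frac2{dr}\le\frac{32D}{da}.\qquad∎$$

### 4.3. Choice of parameters

Given $k$ and $g$, put $\kappa=\max(k,4D)$. It suffices to show $L_{\mathcal C}(k,g)=O(\kappa/g^2)$.

If $g\le8\kappa$, the bound $L_{\mathcal C}(2g,g)\le C_0/g$ of [BS] gives
$$L_{\mathcal C}(k,g)\le L_{\mathcal C}(2g,g)\le8C_0\kappa/g^2.$$

Otherwise $g-1\ge8\kappa$. By Bertrand's postulate there is a prime $d$ with
$$\frac{g-1}{8\kappa}<d\le\frac{g-1}{4\kappa}.$$

- If $d$ divides $g-1$, take $\beta=0$, $b=1$ and $j=(g-1)/d$.
- If not, take $\beta=1$ and write $g-1=2dj+b$ with $0<b<2d$. Then $\gcd(b,d)=1$, because $d$ is prime.

In both cases $j\ge\kappa$, the genus in Lemma 4.1 equals $g$, and $a=jd\ge(g-1)/4$. The lemma gives a pseudo-Anosov class with $m(f)\ge k$ and
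$$\ell_{\mathcal C}(f)\le\frac{1024D\kappa}{(g-1)^2}.$$
This completes the proof of Theorem 3. ∎

## 5. Volume and normal generation

We put a fiber in normal form and read off the monodromy from parallel normal arcs. Adjacent parallel arcs may have opposite coorientations, so we need a more flexible version of Proposition 2.3. Homology in this section has coefficients in $\mathbb F_2$.

### 5.1. A criterion for partially defined maps

Let $\Gamma\subset S$ be cellular, and let $\Gamma_0$ be a subgraph. Let $\rho(\Gamma_0)$ be the dimension of the image of $H_1(\Gamma_0)\to H_1(S)$. Call a face of $\Gamma$ *mixed* if its boundary contains both an edge in $\Gamma_0$ and an edge not in $\Gamma_0$. Let $\mu(\Gamma_0)$ be the number of mixed faces.

**Lemma 5.1.** *Let $g\ge3$, and let $F$ represent $f$. Let $\phi:\Gamma_0\to\Gamma_1$ be an isomorphism between subgraphs of a cellular graph $\Gamma$. Suppose that $\phi$ is homotopic in $S$ to $F|_{\Gamma_0}$, that no edge is periodic under $\phi$, and that*
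$$\rho(\Gamma_0)>\mu(\Gamma_0)+\mu(\Gamma_1).$$
*Then $f$ normally generates $\operatorname{Mod}(S)$.*

*Proof.* Let $E,E_0,E_1$ be the edge sets. Split $E$ into maximal sequences $e,\phi e,\phi^2e,\dots$, and list these sequences one after another. In the resulting linear order, $\phi(e)$ is the successor of $e$ for every $e\in E_0$. So $\phi$ preserves order.

For a subspace $U\subset\mathbb F_2^E$, let $L(U)$ be the set of edges that occur as the largest edge of a nonzero vector of $U$. Gaussian elimination gives $|L(U)|=\dim U$.

Let $B\subset\mathbb F_2^E$ be the span of the face boundaries. For $i=0,1$ put
$$B_i=B\cap\mathbb F_2^{E_i},\qquad B_i'=B\cap\mathbb F_2^{E\setminus E_i},\qquad G=E\setminus L(B),\qquad G_i=E_i\setminus L(B_i).$$

The space $B$ is spanned by $B_i$, $B_i'$ and the boundaries of the $\mu(\Gamma_i)$ mixed faces. The sets $L(B_i)$, $L(B_i')$ and $G_i\setminus G$ are disjoint subsets of $L(B)$. Therefore
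$$|G_i\setminus G|\le\dim B-\dim B_i-\dim B_i'\le\mu(\Gamma_i).\tag{5}$$

The space $B_i$ is the kernel of $H_1(\Gamma_i)\to H_1(S)$. Since $f_*$ is invertible, $\phi(B_0)=B_1$. Since $\phi$ preserves order, it follows that $\phi(G_0)=G_1$.

The cycle space of $\Gamma_0$ has dimension $\rho(\Gamma_0)+\dim B_0$. So the cycle space of $G_0$ has dimension at least $\rho(\Gamma_0)$. Delete from $G_0$ each edge $e$ for which $e\notin G$ or $\phi(e)\notin G$. By (5), fewer than $\rho(\Gamma_0)$ edges are deleted. Thus there is an embedded cycle $c\subset\Gamma_0$ such that all edges of $c$ and of $\phi(c)$ lie in $G$. The smallest edge $e$ of $c$ does not lie in $\phi(c)$.

No nonzero element of $B$ is supported in $G$. Hence the duals of the edges outside $G$ form a connected spanning subgraph of the dual graph of $\Gamma$. Join the two sides of $e$ by a simple path in this subgraph, and close it up across $e$. This gives a simple closed curve $a$ that crosses $c$ once and misses $\phi(c)$. The simple closed curve $\phi(c)$ is homotopic to $F(c)$, so Lemma 2.2 applies. ∎

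### 5.2. Fibers in triangulated manifolds

**Proposition 5.2.** *Let $f\in\operatorname{Mod}(S_g)$, and let $W\subset M_f$ be the exterior of a possibly empty link. Suppose that $W$ is irreducible and has a simplicial triangulation with $t$ tetrahedra. If $g>72t$, then $f$ normally generates $\operatorname{Mod}(S_g)$.*

*Proof.* **Normal form.** Isotope the fiber $S$ so that it meets the solid tori $\overline{M_f\setminus W}$ in as few meridian discs as possible. Since $S$ is incompressible and $M_f$ is irreducible, a compression of $S\cap W$ in $W$ would reduce this number. So $S\cap W$ is incompressible. It is connected and is not an annulus, and $\partial W$ consists of tori, so it is also boundary-incompressible. Moreover $\partial W$ is incompressible, since otherwise $W$ would be a solid torus and $\pi_1(M_f)$ would be cyclic. By Haken's normalization theorem, we may assume that $S\cap W$ is normal.

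Let $\Gamma$ be the intersection of $S$ with the 2-skeleton of $W$. Its edges are normal arcs. Its faces are normal discs and meridian discs, so it is cellular. Cut $M_f$ along $S$ to get $S\times[0,1]$, and coorient $S$ so that its positive side is $S\times0$.

**Three kinds of edges.** In each triangle, the normal arcs form at most three parallel families. Call an arc $e$ *exceptional* if it has no neighbour in its family on its positive side. There are at most $4t$ triangles, and each family has at most two exceptional arcs. So the number $q$ of exceptional arcs satisfies
$$q\le24t.$$

A non-exceptional arc $e$ has a neighbour $\nu(e)$ on its positive side, and the two arcs cobound a rectangle. Call $e$ *direct* if this rectangle lies on the negative side of $\nu(e)$, and *folded* otherwise.

Whether a non-exceptional arc is direct or folded can be read off at either endpoint. One follows the edge of the triangulation in the positive direction to the next point of $S$, and records the side on which one arrives. Hence the graph $\Gamma_0$ of direct arcs and the graph $\Gamma'$ of folded arcs are disjoint, and $\nu$ defines a graph map on each of them.

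**The direct arcs.** The map $\phi=\nu|_{\Gamma_0}$ is an isomorphism onto the graph $\Gamma_1$ of arcs that are direct for the opposite coorientation. The rectangles at direct arcs run from $S\times0$ to $S\times1$. Projecting them to $S$ shows that $\phi$ is homotopic to the restriction of the monodromy. Iterates of $\phi$ move an arc in a fixed direction through its parallel family, so no edge is periodic.

Since $\Gamma_0$ and $\Gamma'$ are disjoint, each mixed face for $\Gamma_0$ has an exceptional edge in its boundary. Thus $\mu(\Gamma_0)\le2q\le48t$. By symmetry, $\mu(\Gamma_1)\le48t$.

**The folded arcs.** We claim that $\rho(Z)\le1$ for every component $Z$ of $\Gamma'$.

On $\Gamma'$, the map $\nu$ is a free involution. The rectangles form an interval bundle over $\Gamma'/\nu$, embedded in $S\times[0,1]$ with all endpoints in $S\times0$.

If $\nu(Z)=Z$, this bundle is nontrivial over some embedded cycle of $Z/\nu$. That gives a properly embedded Möbius band with boundary in $S\times0$. But $H_2(S\times[0,1],S\times0)=0$, so the band is two-sided. This is impossible in an orientable 3-manifold.

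Therefore $\nu(Z)$ is disjoint from $Z$. The rectangles show that $\nu|_Z$ is homotopic in $S$ to the inclusion. So any two loops in $Z$ can be made disjoint by free homotopies in $S$. A noncyclic subgroup of $\pi_1(S)$ contains two elements with crossing axes in the hyperbolic plane. Hence the image of $\pi_1(Z)$ is cyclic, which proves the claim.

**Conclusion.** Deleting the $q$ exceptional edges from $\Gamma$ leaves at most $q+1$ components. Together they carry a subspace of $H_1(S)$ of dimension at least $2g-q$. Each is a point, a component of $\Gamma_0$, or a component of $\Gamma'$. By the claim,
$$\rho(\Gamma_0)\ge2g-q-(q+1)\ge2g-48t-1>96t\ge\mu(\Gamma_0)+\mu(\Gamma_1).$$
Lemma 5.1 completes the proof. ∎

**Proof of Theorem 4.** We use a theorem of Jørgensen and Thurston, proved in detail in [KR]. There is a universal $K$ such that every closed orientable hyperbolic 3-manifold $M$ contains a possibly empty link of closed geodesics whose exterior $W$ has a triangulation with at most $K\operatorname{vol}(M)$ tetrahedra. After subdividing twice and enlarging $K$, we may take the triangulation to be simplicial.

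The exterior $W$ is irreducible, because $M$ is irreducible and no closed geodesic lies in a ball. Proposition 5.2 now gives the first assertion with $c=1/(72K)$.

For fixed $M$, a fibration whose monodromy does not normally generate therefore has fiber genus at most $\operatorname{vol}(M)/c$. Its class has Thurston norm $2g-2$, which is thus bounded. Since $M$ is hyperbolic, the Thurston norm is nondegenerate [T], so there are only finitely many such integral classes. ∎
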